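\documentclass[a4paper]{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}^{N-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Invariant measure of stochastically forced scalar conservation laws with fluxes of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider periodic scalar conservation laws with additive noise, in any dimension. For a non-degenerate flux, Debussche and Vovelle proved that an invariant measure exists if the flux is sub-cubic, and that it is unique if the flux is sub-quadratic. We show that uniqueness requires no restriction on the degree of growth, and we characterize the fluxes for which it holds for every noise. We prove existence for non-degenerate fluxes which are sub-quintic, or which have any degree and oscillate a bounded number of times. We also prove it for every polynomial flux that is affine in no direction, which includes the multi-dimensional Burgers equation. In these cases the measure has moments in every $L^r$, $r<\infty$, and solutions synchronize almost surely. An inequality of De Giorgi type takes the place of the averaging lemma.
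\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the invariant measures of inviscid scalar conservation laws forced by an additive noise. For the periodic Burgers equation in one dimension, they were constructed and described by E, Khanin, Mazel and Sinai \cite{EKMS}. Their variational method extends to potential flows in higher dimension \cite{IK}. Boritchev \cite{Bor} obtained estimates uniform in the viscosity for strongly convex fluxes.

Non-convex fluxes in any dimension were treated by Debussche and Vovelle \cite{DV15}, by means of the kinetic formulation and an averaging lemma. Their approach was extended to degenerate parabolic equations by Chen and Pang \cite{CP}, and to almost periodic solutions by Espitia, Frid and Marroquin \cite{EFM}. Ergodicity is also known for viscous equations \cite{MR,PS}, and for certain monotone fluxes with multiplicative noise \cite{DZZ}. For the inviscid periodic problem with a general flux, we know of no improvement on the growth restrictions of \cite{DV15}.

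\medskip

The equation is
\begin{equation}\label{eq}
du+\dv A(u)\,dt=dW,\qquad x\in\T^N=\R^N/\Z^N,\qquad W(t,x)=\sum_{i\ge1}g_i(x)\beta_i(t),
\end{equation}
where the $\beta_i$ are independent Brownian motions for a filtration $(\mathcal F_t)$. We keep the standing assumptions of \cite{DV15}. The flux $A$ belongs to $C^2(\R;\R^N)$, its derivatives grow at most polynomially (with any degree), and
\begin{equation}\label{noise}
\GG^2:=\sum_i g_i^2\le D_0,\qquad \sum_i|g_i(x)-g_i(y)|^2\le D_1|x-y|^2,\qquad \int_{\T^N}g_i\,dx=0 .
\end{equation}
The spatial mean is conserved. All invariant measures below are probability measures on the space $L^1_0$ of integrable functions with mean zero. Other means are obtained by translating $A$.

Write $a=A'$ and
$$
\iota(\eps)=\sup_{\alpha\in\R,\ \theta\in\Sph}\big|\{\xi\in\R;\ |\alpha+\theta\cdot a(\xi)|<\eps\}\big| .
$$
The main theorem of \cite{DV15} assumes $\iota(\eps)\le c\,\eps^b$ for some $b\in(0,1]$. It gives existence when $|a'(\xi)|\le C(1+|\xi|)$, and uniqueness when $a'$ is bounded. The measure is shown to be carried by $L^r$ for $r<2+\frac b2$ if $N=1$, and for $r<\frac N{N-1}$ if $N\ge2$. We prove the following.

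\begin{theorem}[Invariant measure]\label{th:main}
Assume one of the following conditions.
\begin{itemize}
\item[(a)] $\iota(\eps)\to0$ as $\eps\to0$, and $|a'(\xi)|=o(|\xi|^{1+2/b})$ at infinity, where $b\in(0,1]$ is such that $\iota(\eps)\le c\,\eps^b$ for $\eps\ge1$.
\item[(b)] $\iota(\eps)\to0$ as $\eps\to0$, and there is $n_0$ such that, for each $\theta\in\Sph$, $\R$ is the union of at most $n_0$ intervals on which $\theta\cdot a$ is monotone.
\item[(c)] $A$ is a polynomial and no $\theta\cdot A$, $\theta\in\Sph$, is affine.
\end{itemize}
Then \eqref{eq} has a unique invariant measure $\mu$, and
\begin{equation}\label{concl1}
\int\|u\|_{L^r}^r\,\mu(du)<\infty\quad\text{for all }r\in[1,\infty).
\end{equation}
Any two solutions with data in $L^1_0$ satisfy
\begin{equation}\label{concl2}
\lim_{t\to\infty}\|u^1(t)-u^2(t)\|_{L^1}=0\quad\text{a.s.},
\end{equation}
and the law of each of them converges weakly to $\mu$.
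\end{theorem}

If $\iota$ is finite at one point, covering an interval by shorter ones gives $\iota(\eps)\le c\,\eps$ for $\eps\ge1$. So $b=1$ is always admissible in (a). Thus (a) covers $a'=o(|\xi|^3)$, and in particular all the fluxes of \cite{DV15}. Cases (b) and (c) put no bound on the degree.

Uniqueness holds much more widely. It is governed by the condition that Dafermos \cite{Daf} and Panov \cite{Pan} found for the decay of unforced periodic solutions:
\begin{equation}\label{lattice}
\text{for each }z\in\Z^N\setminus\{0\},\ z\cdot A\text{ is affine on no neighbourhood of }0 .
\end{equation}

\begin{theorem}[Uniqueness]\label{th:uniq}
Under \eqref{lattice}, equation \eqref{eq} has at most one invariant measure. If \eqref{lattice} fails, there are infinitely many invariant measures when $W=0$.
\end{theorem}

Theorem~\ref{th:main} is deduced from a general criterion, which we now state. Let $I$ be a bounded open interval. An $N\times N$ matrix $M$ is \emph{adapted} to $I$ if
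$$
\big|\{\xi\in I;\ |\alpha+\theta\cdot Ma(\xi)|<1\}\big|\le\tfrac12|I|\qquad\text{for all }\alpha\in\R,\ \theta\in\Sph .
$$
We measure the nonlinearity of the flux on $I$ by
$$
\sigma(I)=\sup_{M\text{ adapted to }I}\ \frac{|I|^2}{\|M\|\int_I|Ma'(\xi)|\,d\xi},
$$
with $\sigma(I)=0$ if no matrix is adapted. For $k>0$, let $\Sigma^\pm(k)$ be the supremum of $\sum_j\min(1,\sigma(I_j))$ over finite families of disjoint open subintervals $I_j$ of $\pm(k,2k)$.

\begin{theorem}[General criterion]\label{th:crit}
Assume that
\begin{gather}
\text{for each }\theta\in\Sph,\ \theta\cdot A\text{ is affine on no interval},\label{G}\\
\lim_{k\to\infty}\Sigma^+(k)=\lim_{k\to\infty}\Sigma^-(k)=\infty.\label{H}
\end{gather}
Then all the conclusions of Theorem~\ref{th:main} hold.
\end{theorem}

For instance, if $N=1$ and $|a'|$ is comparable to $\Lambda$ on $I$, then $\sigma(I)\ge c\Lambda|I|^3$. Hence Theorem~\ref{th:crit} applies to $A(\xi)=\sin\xi$, and to $A(\xi)=(1+\xi^2)^{\gamma/2}$ for $\gamma>-1$, $\gamma\ne0,1$.

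\begin{remark}[Higher dimension]
For $N\ge2$, the uniqueness hypotheses of \cite{DV15} cannot hold together. Indeed, $\{\theta\in\Sph;\ |\theta\cdot y|<1\}$ has normalized measure at least $c_N/(1+|y|)$. If $a$ is Lipschitz, it follows that for large $R$
$$
R\,\iota(1)\ge\int_0^R\!\!\int_0^R\frac{c_N\,d\xi\,d\zeta}{1+|a(\xi)-a(\zeta)|}\ge c\,R\log R ,
$$
so $\iota\equiv\infty$. The two-dimensional Burgers flux $a(\xi)=(\xi,\xi^2)$ also has $\iota\equiv\infty$, as one sees from $\xi-\frac{\xi^2}{2k}=\frac k2-\frac{(\xi-k)^2}{2k}$. Case (c) covers $a(\xi)=(\xi,\dots,\xi^N)$ for every $N$.
\end{remark}

\begin{remark}[Limits of the result]
In (c), the directions $\theta\in\Sph$ cannot be replaced by the lattice directions of \eqref{lattice}. Appendix~\ref{app:ex} gives a quadratic flux satisfying \eqref{lattice} and a smooth noise with no invariant measure.

We have been unable to decide whether $\iota(\eps)\to0$ alone implies existence. What remains open are the fluxes violating \eqref{H}. By Theorem~\ref{th:main}, they must both grow fast and oscillate without bound. An instance is $a(\xi)=\xi^2\cos(\xi^{10})$, where the oscillations are so fast that $A$ is bounded. Uniqueness holds for such fluxes by Theorem~\ref{th:uniq}.
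\end{remark}

The proof of existence uses no averaging lemma. We show instead that a solution cannot take values on both sides of an interval $I$ without spending a proportional amount of space-time inside $I$. The constant depends on the flux only through $\sigma(I)$. Summing over disjoint intervals bounds the tails of $u$.

Statements of this type originate in De Giorgi's intermediate value lemma, and De Giorgi's method was brought to conservation laws by Silvestre \cite{Sil}. We prove our inequality with the Bogovski\u{\i} operator, a tool used for kinetic Poincar\'e inequalities in \cite{AAMN,Die}. The use of time intervals on which the noise is small is taken from \cite{EKMS,DV15}. Our tightness argument is in the spirit of the lower bound technique for equicontinuous semigroups \cite{KPS}.

Section~\ref{sec:kin} collects what we need on kinetic solutions. Theorem~\ref{th:crit} is proved in Section~\ref{sec:bound} and Theorem~\ref{th:uniq} in Section~\ref{sec:uniq}. Appendix~\ref{app:H} derives Theorem~\ref{th:main} from Theorem~\ref{th:crit}. Constants denoted $C_N$, $c_N$ depend only on $N$.

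\section{Kinetic solutions}\label{sec:kin}

We use the $L^1$ theory of \cite[Section 2 and Appendix A]{DV15}, which builds on \cite{DV10}. For $u_0\in L^1(\T^N)$ there is a unique adapted solution $u$, with continuous paths in $L^1$. It comes with a random non-negative Radon measure $m$ such that $f=\one_{u>\xi}$ satisfies, weakly and with initial value $\one_{u_0>\xi}$,
\begin{equation}\label{kin}
\partial_tf+a(\xi)\cdot\nabla f=\delta_{u=\xi}\dot W+\partial_\xi\big(m-\tfrac12\GG^2\delta_{u=\xi}\big).
\end{equation}
Moreover $\E\,m(\T^N\times[0,T]\times\{l\le|\xi|\le l+1\})\to0$ as $l\to\infty$. For two solutions,
\begin{equation}\label{contr}
t\mapsto\|u^1(t)-u^2(t)\|_{L^1}\ \text{ is a.s.\ non-increasing},
\end{equation}
and the solutions define a Feller Markov semigroup.

We call \emph{entropy} a smooth convex $\eta\ge0$ such that $\eta''$ has compact support. Test \eqref{kin} with $\eta'$, cut off at infinity. The decay of $m$ allows the cut-off to be removed, and we get
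\begin{multline}\label{ito}
\int\eta(u(t))\,dx+\int_{\T^N\times[0,t]\times\R}\eta''\,dm\\
=\int\eta(u_0)\,dx+\frac12\int_0^t\!\!\int\GG^2\eta''(u)\,dx\,ds+\sum_i\int_0^t\!\!\int g_i\,\eta'(u)\,dx\,d\beta_i .
\end{multline}

Suppose that $|u_0|\le k_0$. Take expectations and let $\eta(\xi)$ increase to $\xi^r$. Induction on the even integer $r$ gives
\begin{equation}\label{apriori}
\E\|u(t)\|_{L^2}^2\le\|u_0\|_{L^2}^2+D_0t,\qquad \sup_{t\le T}\E\|u(t)\|_{L^r}^r<\infty .
\end{equation}
Define the probability measure $\nu_T$ on $\R$ by
$$
\nu_T(J)=\frac1T\,\E\int_0^T|\{x;\ u(t,x)\in J\}|\,dt .
$$
Let $J$ be a bounded open interval disjoint from $[-k_0,k_0]$. Choose $\eta$ vanishing on $[-k_0,k_0]$ in \eqref{ito}, and let $\eta''$ increase to $\one_J$. This gives
\begin{equation}\label{mbound}
\E\,m(\T^N\times[0,T]\times J)\le\tfrac12D_0\,T\,\nu_T(J).
\end{equation}

We also need a pathwise form of the equation. Set
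$$
[W]_T=\sup_{t\le T}\big(\|W(t)\|_{L^\infty}+\|\nabla W(t)\|_{L^1}\big).
$$
By \eqref{noise}, $\sum_i|\nabla g_i|^2\le ND_1$ a.e. By Kolmogorov's criterion, $W$ is then a centred Gaussian variable in the separable Banach space $C([0,T];W^{1,q})$, for any finite $q>\max(N,2)$. Its law charges every ball centred at the origin, so
\begin{equation}\label{ball}
\PP([W]_T\le\delta)>0\qquad\text{for all }T,\delta>0 .
\end{equation}

\begin{lemma}\label{lem:path}
Let $v=u-W$, and let $n$ be the image of $m$ under $(x,t,\xi)\mapsto(x,t,\xi-W(t,x))$. Almost surely, for all $\phi\in C_c^\infty(\R)$,
\begin{multline}\label{path}
\partial_t\int_{-\infty}^v\phi\,d\xi+\dv\int_{-\infty}^v\phi(\xi)a(\xi+W)\,d\xi\\
=-\int_\R\phi'\,dn-\nabla W\cdot\int_{-\infty}^v\phi'(\xi)a(\xi+W)\,d\xi
\end{multline}
weakly, with $v(0)=u_0$. For each entropy $\eta$ there is a deterministic constant $C_\eta$ such that, a.s.\ on $\{[W]_T\le1\}$ and for $t\le T$,
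\begin{equation}\label{pathent}
\int\eta(v(t))\,dx+\int_{\T^N\times[0,t]\times\R}\eta''\,dn\le\int\eta(u_0)\,dx+C_\eta T\,[W]_T .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde W=\sum_i\tilde g_i\beta_i$ be the mollification of $W$ in $x$ at scale $\rho$. For smooth $\psi$, the process $\psi(x)\phi(\xi-\tilde W(t,x))$ is a semimartingale with values in smooth functions. After localization by stopping times, its support in $\xi$ is bounded. Pair it with $f$, and use \eqref{kin} and It\^o's product rule. Apart from the transport term and the term in $m$, what remains is
$$
\sum_i\int\psi\,\phi(u-\tilde W)(g_i-\tilde g_i)\,dx\,d\beta_i+\frac12\int\psi\,\phi'(u-\tilde W)\sum_i(g_i-\tilde g_i)^2\,dx\,dt .
$$
Both terms vanish as $\rho\to0$, since $\sum_i(g_i-\tilde g_i)^2\le D_1\rho^2$. Also $\tilde W\to W$ in $C([0,T];W^{1,q})$. This proves \eqref{path}, with a single null set by separability.

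Now apply the same computation to the compactly supported function $\eta'(\xi-\tilde W)-\eta'(\xi)$, and add \eqref{ito}. In the limit, the left-hand side of \eqref{pathent} equals
$$
\int\eta(u_0)\,dx-\int_0^t\!\!\int\nabla W\cdot\int_{-\infty}^v\eta''(\xi)a(\xi+W)\,d\xi\,dx\,ds .
$$
So we may take $C_\eta=\int\eta''(\xi)\sup_{|w|\le1}|a(\xi+w)|\,d\xi$.
\end{proof}

\begin{remark}
In Theorems~\ref{th:uniq} and~\ref{th:crit}, the polynomial growth of $A$ serves only to quote the Cauchy theory above. No estimate in Sections~\ref{sec:bound} and~\ref{sec:uniq} uses it. An $L^1$ theory without growth assumptions has been developed by Gess and Hofmanov\'a \cite{GH}.
\end{remark}

\section{Uniform bounds and tightness}\label{sec:bound}

\subsection{An intermediate value inequality}

The next lemma says that an indicator function which is almost transported by $N+1$ affinely independent velocities is almost constant.

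\begin{lemma}\label{lem:DG}
Let $w_0,\dots,w_N\in\R^N$. Assume that the matrix $B$ with columns $w_j-w_0$, $1\le j\le N$, is invertible. Let $\tau\ge2\sqrt N\|B^{-1}\|$ and $U=(t_0,t_0+\tau)\times\T^N$. Let $\chi\colon U\to\{0,1\}$ be measurable and satisfy
\begin{equation}\label{DGhyp}
(\partial_t+w_j\cdot\nabla)(\chi+e_j)+\dv(Bh_j)=\pi_j\quad\text{in }\mathcal D'(U),\qquad 0\le j\le N,
\end{equation}
where $e_j\in L^2(U)$, $h_j\in L^2(U;\R^N)$ and the $\pi_j$ are finite measures. Then $p(t)=\int\chi(t,x)\,dx$ satisfies
$$
\int_{t_0}^{t_0+\tau}p(1-p)\,dt\le C_N\sum_{j=0}^N\Big(\|e_j\|_{L^2(U)}^2+\|h_j\|_{L^2(U)}^2+\tau|\pi_j|(U)\Big).
$$
\end{lemma}

\begin{proof}
\textbf{Step 1. The unit cube.} Let $Q=(0,1)^{N+1}$, and let $X\colon Q\to\{0,1\}$ have mean $\bar X$. Suppose that $\partial_lX=\dv E_l+\omega_l$ for each coordinate $l$, with $E_l\in L^2$ and $\omega_l$ a finite measure. We claim that
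\begin{equation}\label{cube}
\int_Q|X-\bar X|^2\le C_N\sum_l\big(\|E_l\|_{L^2}^2+|\omega_l|(Q)\big).
\end{equation}
The Bogovski\u{\i} operator is a linear right inverse of the divergence on functions of mean zero. It is bounded from $L^q(Q)$ to $W^{1,q}_0(Q)$ for every $1<q<\infty$; see \cite[Section III.3]{Gal}. Let $\Psi$ be the image of $X-\bar X$. Taking $q=2$ and then $q>N+1$, we get
$$
\|\nabla\Psi\|_{L^2}\le C_N\|X-\bar X\|_{L^2},\qquad \|\Psi\|_{L^\infty}\le C_N .
$$
The field $\Psi$ is a limit of test functions both in $H^1$ and uniformly. Therefore
$$
\int_Q|X-\bar X|^2=\int_QX\dv\Psi=\sum_l\Big(\int_QE_l\cdot\nabla\Psi_l-\int_Q\Psi_l\,d\omega_l\Big),
$$
and Young's inequality gives \eqref{cube}.

\textbf{Step 2. Change of variables.} Extend all the data periodically. For $x_0\in\T^N$ and $(s,y)\in Q$, put
$$
t=t_0+\tau s,\qquad x=x_0+\tau(sw_0+By),\qquad X(s,y)=\chi(t,x).
$$
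The operator $\tau(\partial_t+w_j\cdot\nabla)$ becomes $\partial_s$ for $j=0$, and $\partial_s+\partial_{y_j}$ for $j\ge1$. The expression $\tau\dv(Bh_j)$ becomes $\dv_yh_j$. Subtracting the equation $j=0$ from the others puts \eqref{DGhyp} in the form of Step 1. The average over $x_0$ of the right-hand side of \eqref{cube} is then at most
$$
\frac{C_N}\tau\sum_j\Big(\|e_j\|_{L^2(U)}^2+\|h_j\|_{L^2(U)}^2+\tau|\pi_j|(U)\Big).
$$

For fixed $s$, the point $x$ ranges over a translate of $K=\tau B(0,1)^N$. This convex set contains a ball of diameter $2\sqrt N$, so $\frac12K$ contains a unit cube $\mathcal C$. For $w\in\mathcal C$ we have $w+\frac12K\subset K$. Hence any periodic $F\ge0$ satisfies
$$
\int_KF\ge\int_{\mathcal C}\int_{\frac12K}F(w+w')\,dw'\,dw=2^{-N}|K|\int_{\T^N}F .
$$
Moreover $\int_{\T^N}|\chi(t)-c|^2\ge p(t)(1-p(t))$ for every constant $c$. So for every $x_0$, the left-hand side of \eqref{cube} is at least $2^{-N}\tau^{-1}\int p(1-p)\,dt$.
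\end{proof}

\subsection{Estimate on an interval of values}

We write $\langle\,\cdot\,\rangle=\frac1T\E\int_0^T\cdot\ dt$.

\begin{proposition}\label{prop:int}
Let $|u_0|\le k_0$ and $T>0$. Let $I$ be a bounded open interval, disjoint from $[-k_0,k_0]$, with $\sigma(I)>0$. Let $\xi_*\in I$ and $p(t)=|\{u(t)>\xi_*\}|$. Then
$$
\langle p(1-p)\rangle\le C_N\Big(1+\frac{D_0}{\sigma(I)}\Big)\nu_T(I).
$$
\end{proposition}

\begin{proof}
\textbf{Step 1. Choice of $N+1$ cells.} Let $M$ be adapted to $I$ and $V=\int_I|Ma'|$. Adaptedness forces $V\ge2$. Divide $I$ into $\ell=\lceil16V\rceil\le17V$ open cells of length $\lambda=|I|/\ell$. Call a cell $J$ \emph{regular} if
$$
\int_J|Ma'|\le\frac12\qquad\text{and}\qquad\nu_T(J)\le\frac8\ell\,\nu_T(I).
$$
Each condition fails for at most $\ell/8$ cells, so the regular cells fill at least three quarters of $I$.

For each regular cell, choose $\phi_J\in C_c^\infty(J)$ with
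$$
\int\phi_J=1,\qquad 0\le\phi_J\le C/\lambda,\qquad|\phi_J'|\le C/\lambda^2,
$$
and set $w_J=\int\phi_J\,a$. Then $|M(a-w_J)|\le\frac12$ on $J$.

Fix a regular cell $J_0$. For each $\theta\in\Sph$, some regular cell $J$ satisfies
\begin{equation}\label{spread}
|\theta\cdot M(w_J-w_{J_0})|\ge\tfrac12 .
\end{equation}
Otherwise $|\theta\cdot M(a-w_{J_0})|<1$ on three quarters of $I$, and $M$ would not be adapted.

Choose regular cells $J_1,\dots,J_N$ maximizing $|\det B|$, where $B$ has columns $w_{J_j}-w_{J_0}$. Write $w_j=w_{J_j}$ and $\phi_j=\phi_{J_j}$. By \eqref{spread}, $B$ is invertible. By Cramer's rule, $w_J-w_0\in B[-1,1]^N$ for each regular $J$. Then \eqref{spread} gives $\sqrt N|(MB)^{\mathsf T}\theta|\ge\frac12$ for all $\theta\in\Sph$, that is, $\|(MB)^{-1}\|\le2\sqrt N$. Consequently
\begin{equation}\label{B}
\|B^{-1}\|\le2\sqrt N\|M\|,\qquad |B^{-1}(a-w_j)|\le\sqrt N\ \text{ on }J_j .
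\end{equation}
Set $\tau=4N\|M\|$, which is admissible in Lemma~\ref{lem:DG}. All these choices are deterministic.

\textbf{Step 2. The transport equations.} Define
$$
\chi=\one_{u>\xi_*},\qquad\rho_j=\int_{-\infty}^u\phi_j\,d\xi,\qquad h_j=B^{-1}\int_{-\infty}^u\phi_j\,(a-w_j)\,d\xi .
$$
By \eqref{B} and the definition of $w_j$,
\begin{equation}\label{inside}
|\rho_j-\chi|\le\one_{u\in I},\qquad|h_j|\le\sqrt N\,\one_{u\in I}.
\end{equation}
Testing \eqref{kin} with $\phi_j$ gives
\begin{gather*}
(\partial_t+w_j\cdot\nabla)\rho_j+\dv(Bh_j)=\phi_j(u)\dot W+\pi_j,\\
\pi_j=\tfrac12\GG^2\phi_j'(u)-\int_\R\phi_j'\,dm .
\end{gather*}
Put $u=u_0$, $m=0$ and $W=0$ for $t<0$. Since $I$ does not meet $[-k_0,k_0]$, for $t<0$ the function $\rho_j=\chi$ is constant and $h_j$, $\pi_j$ and $p(1-p)$ vanish. So the equation holds on $(-\infty,T)\times\T^N$.

Cover $(0,T)$, up to finitely many points, by the windows $(T-(l+1)\tau,T-l\tau)$, $l=0,1,\dots$. The last window may contain negative times. On a window starting at $t_0$, set
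$$
Z_j(t,x)=\sum_i\int_{t_0}^t\big(g_i\,\phi_j(u(s))\big)\big(x-(t-s)w_j\big)\,d\beta_i(s).
$$
This solves $(\partial_t+w_j\cdot\nabla)Z_j=\phi_j(u)\dot W$. Hence \eqref{DGhyp} holds almost surely on each window, with $e_j=\rho_j-\chi-Z_j$.

\textbf{Step 3. Summation.} By It\^o's isometry, $\E\|Z_j(t)\|_{L^2}^2\le D_0\int_{t_0}^t\E\|\phi_j(u(s))\|_{L^2}^2\,ds$. Sum over the windows $U$, and use \eqref{mbound} for $\pi_j$:
\begin{align*}
\sum_U\E\Big(\|Z_j\|_{L^2(U)}^2+\tau|\pi_j|(U)\Big)&\le C\,\frac{\tau D_0}{\lambda^2}\,T\,\nu_T(J_j)\\
&\le C_N\,D_0\,\frac{\|M\|V}{|I|^2}\,T\,\nu_T(I).
\end{align*}
By \eqref{inside}, the terms $\rho_j-\chi$ and $h_j$ contribute at most $C_NT\nu_T(I)$. We conclude by applying Lemma~\ref{lem:DG} on each window and optimizing in $M$.
\end{proof}

\subsection{Bound on the moments}

\begin{proposition}\label{prop:mom}
Assume \eqref{H}, and let $u_0\in L^1_0$ be bounded. Then for all $r\in(1,\infty)$,
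$$
\sup_{T>0}\frac1T\int_0^T\E\|u(t)\|_{L^r}^r\,dt<\infty .
$$
\end{proposition}

\begin{proof}
For $k>0$, set
\begin{gather*}
p^\pm(k)=|\{\pm u(t)>k\}|,\qquad P(k)=\langle p^+(k)+p^-(k)\rangle,\\
S^\pm(k)=\big\langle p^\pm(2k)\,\one_{p^\pm(k)\le1/2}\big\rangle .
\end{gather*}
Let $k>\|u_0\|_{L^\infty}$, and let $I\subset\pm(k,2k)$. With $p$ as in Proposition~\ref{prop:int}, we have $p(1-p)\ge\frac12p^\pm(2k)$ whenever $p^\pm(k)\le\frac12$. Therefore
$$
\min(1,\sigma(I))\,S^\pm(k)\le C_N(1+D_0)\,\nu_T(I).
$$
Sum over disjoint intervals and use \eqref{H}. For large $k$ we obtain
\begin{equation}\label{S}
S^\pm(k)\le\eps(k)P(k),
\end{equation}
where $\eps(k)$ decreases to $0$ and does not depend on $T$.

The case $p^+(k)>\frac12$ is controlled by the zero mean. In that case
$$
\int_0^\infty p^-(\zeta)\,d\zeta=\int u^-\,dx=\int u^+\,dx>\frac k2,
$$
while $p^-(\zeta)\le\frac12$ for all $\zeta>0$. Hence $\int_{k/2}^\infty p^-(\zeta)\,d\zeta\ge\frac k4$, and
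$$
\big\langle\one_{p^+(k)>1/2}\big\rangle\le\frac8k\int_{k/4}^\infty S^-(\zeta)\,d\zeta .
$$
The same holds with the signs exchanged. Combine this with \eqref{S} and the monotonicity of $P$. For large $k$,
$$
P(2k)\le2\eps(k/4)\Big(P(k)+\frac8k\int_{k/4}^\infty P(\zeta)\,d\zeta\Big)\le\frac{20\,\eps(k/4)}k\int_{k/4}^\infty P(\zeta)\,d\zeta .
$$

Let $\mathcal M=\int_0^\infty k^{r-1}P(k)\,dk=\frac1r\langle\|u\|_{L^r}^r\rangle$, which is finite by \eqref{apriori}. Multiply the last inequality by $k^{r-1}$ and integrate over $k>K$. Using $P\le1$ for $k\le K$, we find
$$
2^{-r}\mathcal M\le\frac{K^r}r+20\,\eps(K/4)\,\frac{4^{r-1}}{r-1}\,\mathcal M .
$$
For a large $K$ independent of $T$, the last term is absorbed by the left-hand side.
\end{proof}

\subsection{Decay under a quiet noise}

\begin{proposition}\label{prop:small}
Assume \eqref{G}. For all $R,\eps>0$ there are $T,\delta>0$ with the following property. If $u_0\in L^1_0$ and $\|u_0\|_{L^2}\le R$, then
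$$
\frac1T\int_0^T\|u(t)\|_{L^1}\,dt\le\eps\qquad\text{a.s.\ on }\{[W]_T\le\delta\}.
$$
\end{proposition}

\begin{proof}
Let $\kappa,\delta\in(0,1)$ and $K\ge2$. We work on $\{[W]_T\le\delta\}$, with $v=u-W$. Apply \eqref{pathent} to an entropy lying between $(|\xi|-K)^+$ and $(|\xi|-K+1)^+$, and to an entropy with $\eta''\ge1$ on $[0,1]$. This gives
\begin{gather}
\int(|v(t)|-K)^+dx\le\frac{R^2}{K-1}+C_K\delta T,\label{ui}\\
n(\T^N\times[0,T]\times[0,1])\le C(1+R+\delta T).\label{nmass}
\end{gather}

Fix $\ell$ disjoint open intervals in $(0,\kappa)$, and let $I$ be one of them. By \eqref{G}, $a(I)$ lies in no affine hyperplane. So there are $N+1$ points of $I$ at which the values of $a$ are affinely independent. Choose probability densities $\phi_j\in C_c^\infty(I)$ concentrated near these points, and set $w_j=\int\phi_j\,a$. If the supports are small enough, the matrix $B$ of Lemma~\ref{lem:DG} is invertible and $|B^{-1}(a-w_j)|\le1$ on the support of $\phi_j$. Choose one $\tau$ admissible for all $\ell$ intervals, and let $T$ be a multiple of $\tau$.

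Take $\xi_*\in I$ and $\chi=\one_{v>\xi_*}$. Equation \eqref{path} for $\phi_j$ has the form \eqref{DGhyp}, where $\pi_j$ is its right-hand side and
$$
e_j=\int_{-\infty}^v\phi_j\,d\xi-\chi,\qquad h_j=B^{-1}\int_{-\infty}^v\phi_j(\xi)\big(a(\xi+W)-w_j\big)\,d\xi .
$$
Below, $C'$ may depend on $R$ and on the $\phi_j$ and $\tau$, but not on $T$ or $\delta$. We have $|e_j|\le\one_{v\in I}$ and $|h_j|\le\one_{v\in I}+C'\delta$. By \eqref{nmass}, the total mass of $\pi_j$ is at most $C'(1+\delta T)$.

Let $Y(t)=\min(|\{v(t)>\kappa\}|,|\{v(t)\le0\}|)$. Then $Y^2\le p(1-p)$, and Lemma~\ref{lem:DG} yields
$$
\frac1T\int_0^TY^2\,dt\le\frac{C_N}T\int_0^T|\{v(t)\in I\}|\,dt+C'\Big(\delta+\frac1T\Big).
$$
On averaging over the $\ell$ intervals, the first term on the right becomes at most $C_N/\ell$.

Since $v$ has mean zero,
$$
\tfrac12\|v\|_{L^1}=\int v^+\,dx=\int v^-\,dx\le\kappa+KY+\int(|v|-K)^+\,dx .
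$$
With \eqref{ui}, we arrive at
$$
\frac1T\int_0^T\|u\|_{L^1}\,dt\le\delta+2\kappa+\frac{2R^2}{K-1}+2C_K\delta T+2K\Big(\frac{C_N}\ell+C'\delta+\frac{C'}T\Big)^{1/2}.
$$
Choose $\kappa$, $K$, $\ell$, $T$ and $\delta$, in this order, to make the right-hand side at most $\eps$.
\end{proof}

\subsection{Conclusion and proof of Theorem~\ref{th:crit}}

Let $u^1,u^2$ start from bounded data in $L^1_0$, and let $\eps>0$. By Proposition~\ref{prop:mom}, there is $R$ such that
\begin{equation}\label{R}
\frac1L\int_0^L\PP\Big(\max_{i=1,2}\|u^i(s)\|_{L^2}>R\Big)\,ds\le\eps\qquad\text{for all }L>0 .
\end{equation}
Take $T,\delta$ from Proposition~\ref{prop:small}, and let $\varpi=\PP([W]_T\le\delta)$, which is positive by \eqref{ball}. Call a time $s$ \emph{good} if $\max_i\|u^i(s)\|_{L^2}\le R$, and \emph{quiet} if $[W(s+\cdot)-W(s)]_T\le\delta$. Let $u_s$ be the solution started from $0$ at time $s$.

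If $s$ is good and quiet, Proposition~\ref{prop:small} applies to $u^1$, $u^2$ and $u_s$ on $[s,s+T]$. By \eqref{contr}, almost surely on this event,
\begin{equation}\label{close}
\|u^1(t)-u^2(t)\|_{L^1}\le2\eps,\qquad\|u^1(t)-u_s(t)\|_{L^1}\le2\eps\qquad\text{for }t\ge s+T .
\end{equation}

Fix an integer $\ell$ with $(1-\varpi)^{\ell/2}\le\eps$. For $t\ge\ell T$, let $\Gamma_t$ be the event that one of the times $t-jT$, $1\le j\le\ell$, is both good and quiet. Goodness of $s$ is $\mathcal F_s$-measurable. Quietness of $s$ is independent of $\mathcal F_s$ and is $\mathcal F_{s+T}$-measurable. By successive conditioning, the probability that at least $\ell/2$ of these times are good and that $\Gamma_t$ fails is at most $(1-\varpi)^{\ell/2}$. Markov's inequality then gives
$$
\PP(\Gamma_t^c)\le\eps+\frac2\ell\sum_{j=1}^\ell\PP(t-jT\text{ is not good}).
$$
By \eqref{R},
\begin{equation}\label{Gamma}
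\frac1L\int_{\ell T}^L\PP(\Gamma_t^c)\,dt\le3\eps .
\end{equation}

\emph{Synchronization.} By \eqref{contr}, \eqref{close} and \eqref{Gamma}, the limit of $\|u^1(t)-u^2(t)\|_{L^1}$ exceeds $2\eps$ with probability at most $3\eps$. This proves \eqref{concl2} for bounded data. The general case follows by density and \eqref{contr}.

\emph{Tightness.} The law of $u_{t-jT}(t)$ does not depend on $t$. Choose a compact set $\mathcal K\subset L^1_0$ carrying mass at least $1-\eps/\ell$ for each of these $\ell$ laws. Let $\mu_L$ be the average of the laws of $u^1(t)$ over $t\in[0,L]$. By \eqref{close} and \eqref{Gamma},
$$
\mu_L\big(\{u;\ \operatorname{dist}_{L^1}(u,\mathcal K)\le2\eps\}\big)\ge1-4\eps-\ell T/L .
$$
Since $\eps$ is arbitrary and $L^1_0$ is complete and separable, the sequence $(\mu_L)_{L=1,2,\dots}$ is tight.

By the Krylov--Bogoliubov theorem, any limit point $\mu$ is invariant. The bound \eqref{concl1} follows from Proposition~\ref{prop:mom} and the lower semicontinuity of the $L^r$ norm on $L^1$. Finally, apply \eqref{concl2} with $u^2$ a stationary solution of law $\mu$. This shows that the law of every solution converges to $\mu$, so $\mu$ is the only invariant measure. \qed

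\section{Uniqueness of the invariant measure}\label{sec:uniq}

We now drop \eqref{G} and \eqref{H}. Let $S_t$ be the solution semigroup for $W=0$. We use the following theorem of Dafermos \cite{Daf}, extended to continuous fluxes by Panov \cite{Pan}: under \eqref{lattice}, $S_tu_0\to0$ in $L^1$ as $t\to\infty$ for every bounded $u_0\in L^1_0$.

\subsection{Continuity at zero noise}

\begin{lemma}\label{lem:cont}
Let $u_0\in L^\infty(\T^N)$ and $T,\eps>0$. There is $\delta>0$ such that
$$
\frac1T\int_0^T\|u(t)-S_tu_0\|_{L^1}\,dt\le\eps\qquad\text{a.s.\ on }\{[W]_T\le\delta\}.
$$
\end{lemma}

\begin{proof}
Suppose not. Then there are realizations $(v_l,n_l,W_l)$ with $[W_l]_T\to0$ which satisfy the conclusions of Lemma~\ref{lem:path} (for a countable dense family of entropies), and such that $v_l$ stays away from $S_tu_0$ in $L^1((0,T)\times\T^N)$.

Let $k_0=\|u_0\|_{L^\infty}+1$. By \eqref{pathent}, the $n_l$ are locally bounded, they tend to zero locally on $\{|\xi|>k_0\}$, and
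\begin{equation}\label{tail}
\sup_{t\le T}\int(|v_l(t)|-k_0)^+\,dx\to0 .
\end{equation}
Along a subsequence, $\one_{v_l>\xi}\rightharpoonup f$ weakly-$*$ in $L^\infty$, and $n_l\rightharpoonup n$ vaguely. The function $f$ is non-increasing in $\xi$, equals $1$ for $\xi<-k_0$, and equals $0$ for $\xi>k_0$. The measure $n\ge0$ is supported in $\{|\xi|\le k_0\}$. Passing to the limit in \eqref{path} gives
$$
\partial_tf+a(\xi)\cdot\nabla f=\partial_\xi n,\qquad f(0)=\one_{u_0>\xi}.
$$

So $f$ is a generalized kinetic solution of the unforced equation. A generalized solution with initial value $\one_{u_0>\xi}$ is the indicator function of the solution \cite[Appendix A.3]{DV15}. Thus $f=\one_{S_tu_0>\xi}$. Since this limit takes only the values $0$ and $1$, the convergence is strong in $L^1_{\rm loc}$. With \eqref{tail}, we get $v_l\to S_tu_0$ in $L^1((0,T)\times\T^N)$, a contradiction.
\end{proof}

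\subsection{Conclusion and proof of Theorem~\ref{th:uniq}}

Assume \eqref{lattice}. Let $u_0^1,u_0^2\in L^1_0$ and $\eps>0$, and write $D(t)=\|u^1(t)-u^2(t)\|_{L^1}$. Choose bounded $\tilde u_0^i\in L^1_0$ within $\eps$ of $u_0^i$. By the deterministic decay, there is $T$ such that $\frac1T\int_0^T\|S_t\tilde u_0^i\|_{L^1}\,dt\le\eps$ for $i=1,2$. Lemma~\ref{lem:cont} and \eqref{contr} provide $\delta>0$ such that $\frac1T\int_0^T\|u^i\|_{L^1}\,dt\le3\eps$ a.s.\ on $\{[W]_T\le\delta\}$. By \eqref{contr} and \eqref{ball},
\begin{equation}\label{meet}
\PP(D(T)\le6\eps)>0 .
\end{equation}

Let $\mu_1,\mu_2$ be invariant measures. The pair of solutions driven by the same noise is a Feller process. Start it from $\mu_1\otimes\mu_2$. Its time-averaged laws have the fixed marginals $\mu_1,\mu_2$, so they are tight. Any limit point $\Pi$ is an invariant coupling of $\mu_1$ and $\mu_2$.

Under $\Pi$, the function $\arctan D(t)$ is non-increasing and has constant expectation. So for $\Pi$-almost every initial pair, $D$ is almost surely constant. By \eqref{meet}, this constant is zero. Hence $\Pi$ is carried by the diagonal, and $\mu_1=\mu_2$.

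Conversely, suppose that $z\cdot a=c$ on $[-\kappa,\kappa]$ for some $z\in\Z^N\setminus\{0\}$ and $\kappa>0$. For $0\le\kappa'\le\kappa$, the function $\kappa'\sin(2\pi(z\cdot x-ct))$ is a smooth solution for $W=0$. Giving it a uniformly distributed phase produces an invariant measure, and these measures are distinct for distinct $\kappa'$. \qed

\appendix

\section{The condition at infinity}\label{app:H}

We prove Theorem~\ref{th:main} by checking the hypotheses of Theorem~\ref{th:crit}. If $\theta\cdot A$ is affine on an interval $I$, then $\iota(\eps)\ge|I|$ for all $\eps$. So \eqref{G} holds in cases (a) and (b). It is clear in case (c). It remains to verify \eqref{H}.

\subsection{Case (a)}

Fix an integer $\ell$, and divide $\pm(k,2k)$ into $\ell$ equal intervals $I$. Let $w=(|I|/2c)^{1/b}$. For large $k$ we have $w\ge1$ and $\iota(w)\le|I|/2$. So $M=w^{-1}\mathrm{Id}$ is adapted to $I$, and
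$$
\sigma(I)\ge\frac{|I|\,w^2}{\sup_I|a'|}=c'\,\frac{(k/\ell)^{1+2/b}}{\sup_I|a'|}\longrightarrow\infty\qquad(k\to\infty).
$$
Hence $\liminf_k\Sigma^\pm(k)\ge\ell$ for every $\ell$.

\subsection{Cases (b) and (c)}

\begin{lemma}\label{lem:osc}
Let $|a(\xi)|\le C(1+|\xi|)^d$. Assume that each $\theta\cdot a$ is piecewise monotone with at most $n_0$ pieces. Assume also that there is $\gamma\in(0,1)$ such that, for all large $k$,
\begin{equation}\label{osc}
\osc_I(\theta\cdot a)\ge1
\end{equation}
for all $\theta\in\Sph$ and all intervals $I\subset\pm(k,2k)$ with $|I|\ge k^{1-\gamma}$. Then \eqref{H} holds.
\end{lemma}

\begin{proof}
Let $I\subset\pm(k,2k)$ with $|I|\ge k^{1-\gamma}$, and let $K(I)$ be the closed convex hull of $a(I)$. By John's theorem, there is a matrix $M_0$ such that $M_0K(I)$ lies between concentric balls of radii $1$ and $N$. By \eqref{osc}, $\|M_0\|\le2N$, and therefore
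\begin{equation}\label{vol}
c_N\le\operatorname{vol}K(I)\le Ck^{Nd}.
\end{equation}
Each coordinate of $M_0a$ has at most $n_0$ monotone pieces, and oscillation at most $2N$ on $I$. So $\int_I|M_0a'|\le2n_0N^2$.

Let $\delta>0$ be a constant, to be fixed independently of $k$. There are two possibilities.

If $M_0/\delta$ is adapted to $I$, then $\sigma(I)\ge\delta^2|I|^2/(4n_0N^3)$, which exceeds $1$ for large $k$.

Otherwise, some set $\{\xi\in I;\ |\alpha+\theta\cdot M_0a(\xi)|<\delta\}$ has measure larger than $|I|/2$. It is a union of at most $n_0$ intervals, so it contains an open interval $I'$ with $|I'|\ge|I|/(2n_0)$. The set $M_0K(I')$ lies in a slab of width $2\delta$ and in a ball of radius $N$. Hence $\operatorname{vol}K(I')\le C_N\delta\operatorname{vol}K(I)$.

Fix $s>2Nd/\gamma$, and choose $\delta$ so that $C_N\delta=(2n_0)^{-s}$. Start from an interval of length $k^{1-\gamma/2}$, and replace $I$ by $I'$ as long as the second possibility occurs. Let $j$ be the largest integer with $(2n_0)^j\le k^{\gamma/2}$. During the first $j$ replacements, the length stays at least $k^{1-\gamma}$. After $j$ replacements, the volume would be at most $C'k^{Nd-s\gamma/2}$, which contradicts \eqref{vol} for large $k$.

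So the procedure stops earlier, at a subinterval with $\sigma\ge1$. There are $\lfloor k^{\gamma/2}\rfloor$ disjoint starting intervals, whence $\Sigma^\pm(k)\ge\lfloor k^{\gamma/2}\rfloor$.
\end{proof}

In case (b), $\iota(1)$ is finite, and \eqref{osc} holds on every interval longer than $\iota(1)$.

In case (c), let $d\ge1$ be the degree of $a$, so that we may take $n_0=d$. By compactness of $\Sph$, the largest non-constant coefficient of $\theta\cdot a$ is bounded below in absolute value, uniformly in $\theta$. All norms are equivalent on polynomials of degree at most $d$ modulo constants. By scaling, for $k\ge1$ and $I\subset\pm(k,2k)$,
$$
\osc_I(\theta\cdot a)\ge c\,(|I|/k)^d\osc_{\pm(k,2k)}(\theta\cdot a)\ge c'\,(|I|/k)^d\,k .
$$
So \eqref{osc} holds with $\gamma=1/(2d)$. In both cases Lemma~\ref{lem:osc} applies, and Theorem~\ref{th:main} is proved. \qed

\section{An equation with no invariant measure}\label{app:ex}

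\begin{proposition}
Let $N=2$, let $\alpha$ be a Liouville number, and let $A(\xi)=\xi^2(1,\alpha)$. Then \eqref{lattice} holds. However, there is a noise satisfying \eqref{noise}, smooth in $x$, for which \eqref{eq} has no invariant measure.
\end{proposition}

\begin{proof}
Condition \eqref{lattice} holds because $\alpha$ is irrational. Since $\alpha$ is a Liouville number, we can choose $z_i\in\Z^2$ with $2\le|z_1|<|z_2|<\cdots$ such that
$$
|z_i\cdot(1,\alpha)|\le c_i^8,\qquad\text{where }c_i=|z_i|^{-i}.
$$
Set $g_i(x)=c_i\cos(2\pi z_i\cdot x)$, and let $u$ start from $0$. By \eqref{apriori}, $u$ is a weak solution of \eqref{eq}. Testing with $\cos(2\pi z_i\cdot x)$ gives
$$
\E\Big|\int u(t)\cos(2\pi z_i\cdot x)\,dx-\frac{c_i}2\beta_i(t)\Big|\le2\pi c_i^8\int_0^t\E\|u(s)\|_{L^2}^2\,ds\le\pi D_0c_i^8t^2 .
$$
At $t_i=c_i^{-4}$ the right-hand side equals $\pi D_0$, while $\frac{c_i}2\beta_i(t_i)$ is Gaussian with standard deviation $1/(2c_i)\to\infty$. Hence $\|u(t_i)\|_{L^1}\to\infty$ in probability.

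If there were a stationary solution $U$, then \eqref{contr} would give $\|u(t)\|_{L^1}\le\|U(t)\|_{L^1}+\|U(0)\|_{L^1}$. The right-hand side is bounded in probability, a contradiction.
\end{proof}

\end{document}
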